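\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\MOD}{\mathsf{MOD}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nested}{\textsc{Nested-Spans}}
\newcommand{\subcube}{\textsc{Subcube-Learner}}

\title{Learning constant-depth circuits with modular gates\\ without queries}
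\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider distribution-free learning of $\AC[p]$, the constant-depth circuits with AND, OR
and $\MOD_p$ gates for a prime $p$. Known algorithms for this class rely on membership
queries. For a learner that only sees labelled examples, we know of no earlier bound better
than the $2^n$ of table lookup, even under the uniform distribution.
\emph{Can table lookup be beaten without queries?}

We show that it can, under every distribution.
\begin{enumerate}
\item Polynomial-size $\AC[p]$ circuits of depth $d\ge 3$ are PAC learnable from random
examples in time $2^{n-\Omega(n/\log^{2d-6}n)}$. At depth three this is $2^{(1-\Omega(1))n}$.
\item DNFs of parities with $s$ terms, that is, unions of $s$ affine subspaces of $\F_2^n$,
are PAC learnable in time $n^{O(\sqrt{n\log s})}$.
\end{enumerate}
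Both results come from one structural fact. After points are lifted to their vectors of
low-degree monomials, one of the two label classes spans a smaller space than the two together,
and this holds inside every subset of the cube.
\end{abstract}

\section{Introduction}

Constant-depth circuits are a standard test of whether a lower bound can be turned into a
learning algorithm. For $\AC$, the algorithm of Linial, Mansour and Nisan~\cite{LMN93} runs in
quasi-polynomial time on uniformly random examples. For $\AC[p]$, which adds gates that count
modulo a prime $p$, the lower bounds of Razborov~\cite{Raz87} and Smolensky~\cite{Smo87} were
turned into a quasi-polynomial time learner by Carmosino, Impagliazzo, Kabanets and
Kolokolova~\cite{CIKK16}. That learner also assumes the uniform distribution, and it must choose
its own queries. Learning $\AC[p]$ from random examples is a long-standing problem
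(see~\cite{GJK24}), and candidate weak pseudorandom functions in $\AC[2]$ suggest that it needs
time at least $2^{n^{\Omega(1)}}$~\cite{BCG21}.

In Valiant's distribution-free model~\cite{Val84} much less is known. Every function on
$\bits^n$ can be learned in time about $2^n$ by storing the examples in a table. Servedio and
Tan~\cite{ST17} asked which circuit classes can be learned with \emph{non-trivial savings}, that
is, in time $2^{n-\sigma}$ with $\sigma=\omega(\log n)$. Polynomially many examples determine a
good hypothesis, so the difficulty is computational. Any savings at all for a circuit class
imply lower bounds against it~\cite{OS17}. For $\AC$ circuits of size $s$ and depth $d$,
Servedio and Tan obtained $\sigma=\Omega(n/\log^{d-1}s)$. Their savings for $\AC[p]$ are built
on~\cite{CIKK16}, and so use membership queries. Without queries we are not aware of any
non-trivial algorithm for $\AC[p]$, even for the uniform distribution.

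\medskip
\noindent\textbf{Question.} \emph{Can $\AC[p]$ be learned with non-trivial savings from labelled
examples alone?}
\medskip

Our first theorem shows that it can. We write $\cC_p(n,s,d,k)$ for the functions on $\bits^n$
computed by circuits of depth $d$ with $s$ AND, OR and $\MOD_p$ gates, whose leaves are Boolean
functions of degree at most $k$ over $\F_p$ (Definition~\ref{def:circuits}). Ordinary $\AC[p]$
circuits have $k=1$.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Fix a prime $p$, integers $d\ge3$ and $k\ge1$, and $\beta\in(0,1/2]$. There is a constant $C$
such that whenever $s\ge n$ and $Q:=n/\log^{2d-3}s\ge C$, the following hold with
\[
\sigma=\Omega\!\left(\frac{n\log^2 Q}{\log^{2d-4}s}\right).
\]
\begin{enumerate}
\item $\cC_p(n,s,d,k)$ is PAC learnable under every distribution, with error $\epsilon$ and
confidence $1-\delta$, in time $2^{n-\sigma}\cdot\log(2/\delta)/\epsilon$.
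\item $\cC_p(n,s,d,k)$ has a deterministic online learner that makes at most $2^{n-\sigma}$
mistakes and spends time $2^{\beta n}$ on each example.
\end{enumerate}
\end{restatable}

For polynomial size the savings are $\Omega(n/\log^{2d-6}n)$. At depths three and four this
exceeds the bound of~\cite{ST17} even for circuits with no modular gates. The savings remain
non-trivial up to size $2^{cn^{1/(2d-3)}}$ for a constant $c>0$. For comparison, the lower bound
of~\cite{OSS19} for computing majority in $\AC[2]$ is $2^{\Omega(n^{1/(2d-4)})}$. The hypothesis
in the first item is a Boolean circuit, written down within the stated time. It is exponentially
large, and we do not claim that it can be evaluated in polynomial time
(see Remark~\ref{rem:cost}).

At depth two one expects more than savings. Polynomial-size DNFs were learned in time
$2^{\tilde O(\sqrt n)}$ by Bshouty~\cite{Bsh96} and in time $2^{\tilde O(n^{1/3})}$ by Klivans
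and Servedio~\cite{KS04}. These algorithms use low-degree threshold functions over the reals,
which cannot express even one long parity. They therefore do not apply to \emph{DNFs of
parities}~\cite{CS16}, whose satisfying sets are unions of affine subspaces of $\F_2^n$. For
polynomially many terms, the best distribution-free bound we know is $2^{O(n/\log n)}$. It
follows by boosting the agnostic parity learner of~\cite{KMV08}, as in~\cite{KKL20}.

\medskip
\noindent\textbf{Question.} \emph{Can a union of polynomially many affine subspaces of $\F_2^n$
be learned in time $2^{n^{1-\Omega(1)}}$?}
\medskip

Our second theorem gives such an algorithm, and it allows polynomial equations in place of
linear ones.

\begin{restatable}{theorem}{twothm}\label{thm:two}
Fix a prime $p$ and an integer $k\ge1$. For $s\ge2$, let $T=n^{O(n^{k/(k+1)}(\log s)^{1/(k+1)})}$.
\begin{enumerate}
\item $\cC_p(n,s,2,k)$ is PAC learnable under every distribution in time
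$T\cdot\log(2/\delta)/\epsilon$.
\item $\cC_p(n,s,2,k)$ has a deterministic online learner that makes at most $T$ mistakes and
spends time $T$ on each example.
\end{enumerate}
\end{restatable}

With $p=2$ and $k=1$, unions of $s$ affine subspaces are learned in time $n^{O(\sqrt{n\log s})}$.
The same bound holds for XORs of $s$ ANDs of parities.

\subsection{Overview of Techniques}

Our starting point is the \emph{dimension gap amplification} of Chen, De and
Vijayaraghavan~\cite{CDV21}. To separate samples from two subspaces $A_1\subset A_0$, they map
each point $x$ to the vector $\phi_\ell(x)$ of its monomials of degree at most $\ell$. A subspace
of dimension $t$ lifts to a set of rank $\binom{t}{\le\ell}$, so a modest gap between the two
dimensions becomes a large one. Linear dependencies among the lifted samples then reveal which
of them came from $A_1$. We use the lifted rank
\[
r_\ell(B)=\dim\spn\{\phi_\ell(x):x\in B\}
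\]
as a measure of size for arbitrary sets $B\subseteq\bits^n$, and we look for a gap between the
label classes of a circuit.

\paragraph{Learning from a gap.}
Say that $f:\bits^n\to\bits$ has an \emph{$(\ell,\gamma)$-gap} if
\[
\min_{b\in\bits} r_\ell\big(X\cap f^{-1}(b)\big)\le(1-\gamma)\,r_\ell(X)
\qquad\text{for every }X\subseteq\bits^n .
\]
A point outside the span of one class must belong to the other. We can classify all such points
and repeat inside the span. Because the gap holds for every $X$, this process never gets stuck,
and no assumption on the distribution is needed. The resulting rule \nested{} maps a set $S$ of
labelled examples to a hypothesis $h_S$.

\begin{restatable}{theorem}{gapthm}\label{thm:gap}
Suppose that $f$ has an $(\ell,\gamma)$-gap with $\gamma>0$. Let $R=\binom{n}{\le\ell}$ and
$M=2R/\gamma$. For every set $S$ of examples labelled by $f$:
\begin{enumerate}
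\item $h_S$ agrees with $S$. It is built in time $\poly(n,R)(|S|+1)$ and evaluated in time
$\poly(n,R)$.
\item $h_S=h_{S'}$ for some $S'\subseteq S$ with $|S'|\le M$.
\end{enumerate}
Moreover, the online learner that predicts with $h_S$, where $S$ is the set of its past
mistakes, makes at most $M$ mistakes.
\end{restatable}

\paragraph{Gaps for circuits (Theorem~\ref{thm:two}).}
The Razborov--Smolensky method replaces an OR gate by a few random linear combinations of its
inputs. The replacement errs where all these combinations vanish although some input is true.
Usually one bounds the \emph{probability} of this error set. We bound its \emph{lifted rank}.
Each new combination cuts the rank by a fixed factor, just as each new linear equation cuts the
lifted rank of a subspace in~\cite{CDV21}. Once the errors have small rank compared with $X$,
many low-degree polynomials vanish on all of them. Multiplying these by the inputs of the output
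gate gives polynomials that vanish on a whole label class, and this is the gap. At depth two,
degree $O(\sqrt{n\log s})$ suffices for linear leaves.

\paragraph{Larger depth (Theorem~\ref{thm:main}).}
The factor gained by one cut depends on how fast $r_j(B)$ grows with $j$. For deeper circuits we
need very slow growth, so we take $\ell$ slightly below $n/2$. Then $R$ is only slightly below
$2^n$, and linear algebra in dimension $R$ is too expensive. We therefore split the cube into
subcubes of dimension a small constant times $n$. The hypothesis stores the examples and does
the linear algebra only for the subcube that contains its input.

\medskip
Several ingredients come from earlier work. \nested{} is the closure algorithm of Helmbold,
Sloan and Warmuth~\cite{HSW90} for nested differences, run on the lifted points. Bounds on
$r_\ell$ through downward closed families of monomials appear in~\cite{KeS05,NW15}. Kopparty and
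Srinivasan~\cite{KoS18} used polynomials that vanish on the Razborov--Smolensky errors to prove
lower bounds for $\AC[2]$, and to compress such circuits when the whole truth table is given.
In proof complexity, Braun~\cite{Bra26} recently used a polynomial that vanishes on many affine
subspaces, and Pang~\cite{Pan26} measured approximation errors by rank.
Claim~\ref{clm:growth} and Lemma~\ref{lem:amplify} below are versions, for sets of points, of
lemmas in~\cite{Pan26}, and we include their short proofs. What we add is the gap between the
label classes inside every set, and the learning algorithms that follow from it.

\section{Preliminaries}

We first fix the circuits and the learning models. The prime $p$ is a constant throughout.

\begin{definition}\label{def:circuits}
A \emph{degree-$k$ leaf} is a function $\bits^n\to\bits$ that agrees with a polynomial of degree
at most $k$ over $\F_p$. A $\MOD_p$ gate outputs $1$ when its number of true inputs is not
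divisible by $p$. The class $\cC_p(n,s,d,k)$ consists of the functions computed from degree-$k$
leaves by circuits of depth at most $d$ with at most $s$ AND, OR and $\MOD_p$ gates of unbounded
fan-in. Leaves and negations count towards neither size nor depth.
\end{definition}

Literals and constants are degree-$1$ leaves, and so are parities when $p=2$. The class is
closed under negation, and fixing some variables does not increase $s$, $d$ or $k$.

\begin{definition}
A \emph{PAC learner} receives independent examples $(x,f(x))$, where $x$ is drawn from an unknown
distribution $\cD$ on $\bits^n$. With probability at least $1-\delta$ it must output a Boolean
circuit $h$ with $\Pr_{x\sim\cD}[h(x)\ne f(x)]\le\epsilon$. Its running time includes the time to
write $h$. An \emph{online learner} receives an arbitrary sequence of points, and predicts each
label before seeing it. Both learners know the parameters of the class and run on a random
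access machine. Neither makes queries.
\end{definition}

\subsection*{Some useful notation}
\begin{enumerate}
\item Logarithms are to base two, and $\binom{n}{\le\ell}=\sum_{i\le\ell}\binom ni$.
\item Polynomials are over $\F_p$ and are viewed as functions on $\bits^n$, so we may take them
to be multilinear. For $A\subseteq[n]$ we write $x_A=\prod_{i\in A}x_i$, and
$\phi_\ell(x)=(x_A)_{|A|\le\ell}$. The constant coordinate ensures that $\phi_\ell(x)\ne0$.
\item $\cP_\ell(B)$ is the space of functions $B\to\F_p$ given by polynomials of degree at most
$\ell$. Since row rank equals column rank, $\dim\cP_\ell(B)=r_\ell(B)$. Clearly
$r_\ell(B\cup B')\le r_\ell(B)+r_\ell(B')$.
\item When $f$ is understood, $X_b=X\cap f^{-1}(b)$.
\end{enumerate}

\subsection*{Some useful facts about lifted rank}

The first claim limits how fast the lifted rank of any set can grow with the degree.

\begin{claim}\label{clm:growth}
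Let $B\subseteq\bits^n$ and $1\le j\le n$.
\begin{enumerate}
\item $r_j(B)\le\frac{n+1}{j}\,r_{j-1}(B)$.
\item If $w$ is a positive integer with $16w^2\le n$ and $j\ge\frac n2-\frac{n}{16w}$, then
$r_j(B)\le e^{2/w}\,r_{j-1}(B)$.
\end{enumerate}
\end{claim}

\begin{proof}
Order the subsets of $[n]$ by size, breaking ties by $\sum_{i\in A}2^i$. Call $A$
\emph{redundant} if, as a function on $B$, the monomial $x_A$ is a linear combination of earlier
monomials. Let $b_i$ be the number of non-redundant sets of size $i$. The non-redundant monomials
of degree at most $j$ form a basis of $\cP_j(B)$, so $r_j(B)=b_0+\dots+b_j$.

If $A$ is redundant and $u\notin A$, then $A\cup\{u\}$ is redundant. Indeed, multiply the
relation for $x_A$ by $x_u$, and note that $A'\cup\{u\}$ precedes $A\cup\{u\}$ whenever $A'$
precedes $A$. So the non-redundant sets are closed under taking subsets. Counting containments
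between sizes $i-1$ and $i$ gives
\begin{equation}\label{eq:lym}
i\,b_i\le(n-i+1)\,b_{i-1}.
\end{equation}
In particular $b_j\le\frac{n-j+1}{j}\,r_{j-1}(B)$, which is the first item.

For the second item, let $j-w<i\le j$. Since $w\le n/(16w)$, we have
$i-1\ge\frac n2(1-\frac1{4w})$. By~\eqref{eq:lym},
\[
b_{i-1}\ge\frac{1-1/(4w)}{1+1/(4w)}\,b_i\ge\Big(1-\frac1{2w}\Big)b_i .
\]
Hence each of $b_{j-1},\dots,b_{j-w}$ is at least $b_j/2$. It follows that
$b_j\le(2/w)\,r_{j-1}(B)$, and so $r_j(B)\le(1+2/w)\,r_{j-1}(B)$.
\end{proof}

The next claim describes the effect of imposing one polynomial equation.

\begin{claim}\label{clm:cut}
Let $\lambda$ be a polynomial of degree at most $\kappa\le j$. Split $B$ into
$B^0=\{x\in B:\lambda(x)=0\}$ and $B^1=B\setminus B^0$. Then
$r_j(B^0)\le r_j(B)-r_{j-\kappa}(B^1)$.
\end{claim}

\begin{proof}
Restriction maps $\cP_j(B)$ onto $\cP_j(B^0)$. Its kernel contains the functions $\lambda q$ with
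$\deg q\le j-\kappa$. Since $\lambda$ vanishes nowhere on $B^1$, these functions form a space of
dimension $r_{j-\kappa}(B^1)$.
\end{proof}

We will also use Occam's razor~\cite{BEHW87} in the following form.

\begin{claim}\label{clm:occam}
Fix $f$, and let $S\mapsto h_S$ be a rule defined on sets of examples labelled by $f$. Suppose
that $h_S$ always agrees with $S$, and that $h_S=h_{S'}$ for some $S'\subseteq S$ with
$|S'|\le M$. If $S$ is the set of examples seen in $\lceil((n+1)M+\ln(1/\delta))/\epsilon\rceil$
draws from $\cD$, then $h_S$ has error at most $\epsilon$ with probability at least $1-\delta$.
\end{claim}

\begin{proof}
There are at most $(2^n+1)^M\le e^{(n+1)M}$ possible functions $h_{S'}$. One whose error exceeds
$\epsilon$ agrees with $t$ draws with probability at most $e^{-\epsilon t}$. Take a union bound.
\end{proof}

\section{Learning from a Dimension Gap}

This section analyses \nested{} (Algorithm~\ref{alg:nested}) and proves Theorem~\ref{thm:gap},
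which we recall.

\gapthm*

\begin{algorithm}[h]
\caption{\nested}\label{alg:nested}
\KwIn{a degree $\ell$ and a set $S$ of labelled examples from $\bits^n$.}
\KwOut{a hypothesis $h_S:\bits^n\to\bits$.}
Set $R=\binom{n}{\le\ell}$ and $V_0(S)=\F_p^R$\;
\For{$t=1,\dots,2R$}{
$V_t(S)=\spn\{\phi_\ell(x):(x,b)\in S,\ b\equiv t \bmod 2,\ \phi_\ell(x)\in V_{t-1}(S)\}$\;
}
\Return{$h_S$, where $h_S(x)$ is the parity of the largest $t$ with $\phi_\ell(x)\in V_t(S)$}\;
\end{algorithm}

The spaces form a decreasing chain. By induction on $t$, they can only grow when examples are
added: $V_t(S)\subseteq V_t(S')$ if $S\subseteq S'$. So it is enough to bound their dimensions
for the full truth table. Write $V_t^*$ for the space obtained when $S$ contains all $2^n$
examples.

\begin{claim}\label{clm:chain}
If $f$ has an $(\ell,\gamma)$-gap, then $\sum_{t}\dim V_t^*\le2R/\gamma$ and $V^*_{2R}=\{0\}$.
\end{claim}

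\begin{proof}
Fix $t\le 2R-2$ and let $X=\{x:\phi_\ell(x)\in V_t^*\}$, so that $r_\ell(X)\le\dim V_t^*$. Let
$b\equiv t+1 \bmod 2$. By construction,
\[
V_{t+2}^*\subseteq V_{t+1}^*=\spn\,\phi_\ell(X_b)
\qquad\text{and}\qquad
V_{t+2}^*\subseteq\spn\,\phi_\ell(X_{1-b}).
\]
The gap now gives $\dim V_{t+2}^*\le(1-\gamma)\dim V_t^*$. Summing two geometric series proves
the first statement. A nonzero dimension drops by at least one every two steps, which proves the
second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\Psi(S)=\sum_{t\ge1}\dim V_t(S)$. By Claim~\ref{clm:chain} and monotonicity,
$\Psi(S)\le M$ and $V_{2R}(S)=\{0\}$.

Suppose that $h_S(x)\ne f(x)$, and let $S^+=S\cup\{(x,f(x))\}$. Let $t$ be the largest index
with $\phi_\ell(x)\in V_t(S)$. Then $t<2R$, because $\phi_\ell(x)\ne0$, and
$f(x)\equiv t+1\bmod 2$. Since $\phi_\ell(x)\in V_t(S^+)$, the construction puts $\phi_\ell(x)$
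in $V_{t+1}(S^+)$. It is not in $V_{t+1}(S)$, so $\Psi(S^+)>\Psi(S)$. This proves the mistake
bound. It also shows that $S^+\ne S$, so $h_S$ agrees with $S$. The time bounds follow from
Gaussian elimination.

For the second item, choose for each $t\ge1$ a basis of $V_t(S)$ among the vectors that span it
in line~3. Let $S'$ consist of the corresponding examples. Then $|S'|\le\Psi(S)\le M$, and
$V_t(S')=V_t(S)$ for all $t$ by induction.
\end{proof}

\section{Dimension Gap Amplification for Circuits}

We now show that small circuits have a gap. The main statement is Lemma~\ref{lem:circuit}. Its
proof uses the following lemma once for each OR gate.

\begin{lemma}\label{lem:amplify}
Let $\kappa\le j$ and $g\ge1$, and suppose that $r_j(B)\le g\cdot r_{j-\kappa}(B)$ for every
$B\subseteq\bits^n$. Let $P_1,\dots,P_t$ be polynomials of degree at most $\kappa$, and let $Z$ be
a set containing none of their common zeros. Then for every $h\ge0$ there are linear
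combinations $\lambda_1,\dots,\lambda_h$ of the $P_i$ such that
\[
r_j\big(\{x\in Z:\lambda_1(x)=\dots=\lambda_h(x)=0\}\big)\le\Big(1-\frac1{2g}\Big)^h\,r_j(Z).
\]
\end{lemma}

\begin{proof}
It suffices to treat $h=1$, because the hypothesis on $Z$ passes to its subsets. Choose
$Y\subseteq Z$ whose lifts under $\phi_{j-\kappa}$ form a basis of $\spn\,\phi_{j-\kappa}(Z)$. A
uniformly random linear combination of the $P_i$ is nonzero at a given point of $Z$ with
probability $1-1/p\ge1/2$. So some combination $\lambda$ is nonzero on at least half of $Y$. The
set $Z^1=\{x\in Z:\lambda(x)\ne0\}$ then satisfies
\[
r_{j-\kappa}(Z^1)\ge\frac{|Y|}{2}=\frac{r_{j-\kappa}(Z)}{2}\ge\frac{r_j(Z)}{2g}.
\]
Claim~\ref{clm:cut} completes the proof.
\end{proof}

\begin{lemma}\label{lem:circuit}
Let $f\in\cC_p(n,s,d,k)$ with $d\ge2$, and let $L=\lceil\ln(4s)\rceil$. Given positive integers
$g_1,\dots,g_{d-1}$, put
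\[
k_0=k,\qquad k_i=2pL\,g_i\,k_{i-1}\quad(1\le i\le d-1).
\]
Let $j\ge k_{d-2}$, and suppose that
\begin{equation}\label{eq:growth}
r_j(B)\le g_i\cdot r_{j-k_{i-1}}(B)\qquad\text{for all }B\subseteq\bits^n\text{ and }1\le i\le d-1.
\end{equation}
Then, with $\ell=j+k_{d-1}$, every $X\subseteq\bits^n$ satisfies
\[
\min\{r_\ell(X_0),\,r_\ell(X_1)\}\le r_\ell(X)-\tfrac14\,r_j(X).
\]
\end{lemma}

\begin{proof}
By De Morgan's laws we may assume that there are no AND gates. The conclusion is the same for
$f$ and its negation, so we may also assume that $f$ is the output of an OR gate or a $\MOD_p$
gate. Fix $X$.

\medskip
\noindent\textbf{Approximating the gates below the output.}
Give leaves height $0$, and give each gate height one more than the largest height of its
inputs. Negations do not change height. To every node $v$ below the output, of height
$i\le d-1$, we assign a $\bits$-valued polynomial $P_v$ of degree at most $k_i$. A leaf is
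assigned its own polynomial, and the negation of $u$ is assigned $1-P_u$. A $\MOD_p$ gate is
assigned $(\sum_uP_u)^{p-1}$, where $u$ ranges over its inputs.

For an OR gate $v$ of height $i$, let $Z$ be the set of $x\in X$ at which $P_u(x)=1$ for some
input $u$. Apply Lemma~\ref{lem:amplify} to these $P_u$, with $\kappa=k_{i-1}$, $g=g_i$ and
$h=2g_iL$. Put
\[
P_v=1-\prod_{t=1}^{h}\big(1-\lambda_t^{\,p-1}\big),\qquad
E_v=\{x\in Z:\lambda_1(x)=\dots=\lambda_h(x)=0\}.
\]
The degree of $P_v$ is at most $(p-1)hk_{i-1}\le k_i$. On $X\setminus E_v$ it equals the OR of
the $P_u$. Moreover $r_j(E_v)\le e^{-L}r_j(X)\le r_j(X)/(4s)$.

Let $E$ be the union of the sets $E_v$. Then
\begin{equation}\label{eq:errors}
r_j(E)\le\tfrac14\,r_j(X),
\end{equation}
and by induction on height, every $P_v$ equals the value of node $v$ on $X\setminus E$.

\medskip
\noindent\textbf{The output gate.}
For each $y\in X_1\setminus E$ there is a polynomial $c_y$ of degree at most $k_{d-1}$ that is
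nonzero at $y$ and vanishes on $X_0\setminus E$. If the output gate is an OR, take $P_u$ for an
input $u$ that is true at $y$. If it is a $\MOD_p$ gate, take $\sum_uP_u$.

For $b\in\bits$, the difference $r_\ell(X)-r_\ell(X_b)$ is the dimension of the space of
functions in $\cP_\ell(X)$ that vanish on $X_b$. We show that one of these two spaces has
dimension at least $r_j(X)/4$.

\smallskip
\noindent\emph{Case 1: $r_j(X_1)\le r_j(X)/2$.}
The functions in $\cP_j(X)$ that vanish on $X_1$ form a space of dimension at least $r_j(X)/2$,
and $\cP_j(X)\subseteq\cP_\ell(X)$.

\smallskip
\noindent\emph{Case 2: $r_j(X_1)>r_j(X)/2$.}
By~\eqref{eq:errors}, there is a set $Y\subseteq X_1$ with $|Y|\ge r_j(X)/4$ whose lifts under
$\phi_j$ are linearly independent modulo $\spn\,\phi_j(E)$. In particular $Y$ is disjoint from
$E$. A linear functional of $\phi_j(x)$ is a polynomial of degree at most $j$. So for each
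$y\in Y$ there is such a polynomial $q_y$ that equals $1$ at $y$ and vanishes on
$E\cup(Y\setminus\{y\})$. The product $q_yc_y$ has degree at most $\ell$. It vanishes on $X_0$,
because $q_y$ vanishes on $E$ and $c_y$ vanishes on $X_0\setminus E$. Among the points of $Y$ it
is nonzero only at $y$. These $|Y|$ products are therefore linearly independent in $\cP_\ell(X)$.
\end{proof}

\section{Learning Circuits of Depth Two}

For depth two we combine Lemma~\ref{lem:circuit} with the first item of
Claim~\ref{clm:growth}.

\twothm*

\begin{proof}
We may assume that $n$ is large. Let $L=\lceil\ln(4s)\rceil$ and $J=n^{k/(k+1)}L^{1/(k+1)}$, so
that $(n/J)^kL=J$. If $J\ge n/8$, table lookup already takes time $2^{O(J)}$. Otherwise put
$j=\lceil4J\rceil$. Then $2k\le j\le n$.

For $j-k<i\le j$ we have $(n+1)/i\le4n/j\le n/J$. Applying the first item of
Claim~\ref{clm:growth} $k$ times shows that~\eqref{eq:growth} holds with
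$g_1=\lceil(n/J)^k\rceil\le2(n/J)^k$. For this choice $k_1=2pLg_1k\le4pkJ$, and so
$\ell=j+k_1=O(J)$.

Let $R=\binom{n}{\le\ell}=n^{O(J)}$. If $X$ is nonempty then $r_j(X)\ge1$. Since ranks are
integers, Lemma~\ref{lem:circuit} gives
\[
\min\{r_\ell(X_0),r_\ell(X_1)\}\le r_\ell(X)-1\le(1-1/R)\,r_\ell(X).
\]
Thus $f$ has an $(\ell,1/R)$-gap, and Theorem~\ref{thm:gap} applies with $M=2R^2$. This gives the
online learner. Claim~\ref{clm:occam} gives the PAC learner, whose output is a circuit of size
$\poly(n,R)$ that tests membership in the spaces $V_t(S)$.
\end{proof}

\section{Learning Circuits of Larger Depth}

We turn to Theorem~\ref{thm:main}. The learner is Algorithm~\ref{alg:subcube}.

\mainthm*

\begin{algorithm}[h]
\caption{\subcube}\label{alg:subcube}
\KwIn{a subcube dimension $m$, a degree $\ell$ and a set $S$ of labelled examples.}
\KwOut{a circuit $H_S$ on inputs $(u,z)\in\bits^{n-m}\times\bits^m$.}
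Build a circuit that, given $u$, outputs the table of $S_u=\{(z,b):((u,z),b)\in S\}$\;
Build a circuit that, given such a table and $z$, runs \nested{} with degree $\ell$ on $m$
variables and outputs $h_{S_u}(z)$\;
\Return{the composition of the two circuits}\;
\end{algorithm}

The next lemma shows that on each subcube, the bound $M$ of Theorem~\ref{thm:gap} is much smaller
than the number of points.

\begin{lemma}\label{lem:deep}
Let $d\ge3$, $L=\lceil\ln(4s)\rceil$ and $K=k(18pL)^{d-2}$. Let $a$ be an integer with
$1\le a\le L$ and
\begin{equation}\label{eq:room}
2^{15}\,p\,9^a\,L\,K^2\le m .
\end{equation}
Then there are $\ell$ and $\gamma$, given explicitly by these parameters, such that every
$f\in\cC_p(m,s,d,k)$ has an $(\ell,\gamma)$-gap and
\[
\frac{2}{\gamma}\binom{m}{\le\ell}\le8\cdot2^m\exp\Big(-\frac{a^2m}{2^{12}K^2}\Big).
\]
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:circuit} take $g_1=\dots=g_{d-2}=9$ and $g_{d-1}=9^a$. Then $k_{d-2}=K$, and
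$\Delta:=k_{d-1}=2pL9^aK$. Let $w=\lceil K/a\rceil$. Since $a\le L\le K$,
\[
k_{d-3}\le w\le K\qquad\text{and}\qquad w\le2K/a .
\]
Condition~\eqref{eq:room} says that $2^{14}\Delta K\le m$. Hence
\begin{equation}\label{eq:delta}
K\le\Delta\le\frac{m}{2^{14}w}\qquad\text{and}\qquad16w^2\le m .
\end{equation}
Put $\ell=\lfloor\frac m2-\frac{m}{32w}\rfloor$ and $j=\ell-\Delta$. By~\eqref{eq:delta},
\[
j-K\ge\frac m2-\frac m{32w}-3\Delta\ge\frac m2-\frac m{16w}>0 .
\]
So the second item of Claim~\ref{clm:growth} applies at every degree from $j-K$ to $\ell$: in
this range, each step multiplies the rank of any set by at most $e^{2/w}$.

We check~\eqref{eq:growth}. For $i\le d-2$ we have $k_{i-1}\le w$, so $k_{i-1}$ steps multiply
the rank by at most $e^2\le9$. For $i=d-1$, the $K$ steps multiply it by at most
$e^{2K/w}\le e^{2a}\le9^a$. Thus Lemma~\ref{lem:circuit} applies. Since also
$r_j(X)\ge e^{-2\Delta/w}r_\ell(X)$, it gives an $(\ell,\gamma)$-gap with
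\[
\gamma=\tfrac14e^{-2\Delta/w}\ge\tfrac14\exp\Big(-\frac{m}{2^{13}w^2}\Big).
\]
By Hoeffding's inequality, $\binom{m}{\le\ell}\le2^m\exp(-m/(2^9w^2))$. Therefore
\[
\frac2\gamma\binom{m}{\le\ell}\le8\cdot2^m\exp\Big(-\frac{m}{2^{10}w^2}\Big),
\]
and $w\le2K/a$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Hidden constants in this proof depend on $p,d,k,\beta$ but not on $C$. Since $n\ge Q\ge C$, we may
assume that $n$ is large.

\medskip
\noindent\textbf{Parameters.}
Encode a set of examples on $m$ variables by a table of $2\cdot2^m$ bits, one for each pair
$(z,b)$. Given the table and a point $z$, running \nested{} and evaluating its hypothesis takes
time polynomial in $2^m$. So there is a constant $c\ge1$ such that this computation takes time
at most $2^{cm}$, and a circuit for it can be written in time $2^{cm}$. Put
\[
m=\lfloor\beta n/(2c)\rfloor,\qquad a=\lfloor\tfrac14\log Q\rfloor,
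\]
and let $L$ and $K$ be as in Lemma~\ref{lem:deep}. We have $1\le a\le L$, because
$C\le Q\le n\le s$. Also $9^a\le Q^{0.8}$, so
\[
2^{15}\,p\,9^aLK^2=O\big(Q^{0.8}\log^{2d-3}s\big)=O\big(n\,Q^{-0.2}\big).
\]
This is at most $m$ if $C$ is large enough, so~\eqref{eq:room} holds. Take $\ell$ and $\gamma$
from Lemma~\ref{lem:deep}, and define
\[
\tau=\frac{a^2m}{2^{12}K^2}
=\Omega\Big(\frac{n\log^2Q}{\log^{2d-4}s}\Big)=\Omega\big(Q\log^2Q\cdot\log s\big).
\]
The last expression shows that $\tau$ exceeds any prescribed multiple of $\log n$ once $C$ is
large. Also $\tau\le n/2^{12}$, since $a\le K$. We prove the theorem with $\sigma=\tau/2$.

\medskip
\noindent\textbf{Correctness.}
For each $u\in\bits^{n-m}$, the function $f(u,\cdot)$ lies in $\cC_p(m,s,d,k)$, and
$H_S(u,z)=h_{S_u}(z)$. Apply Theorem~\ref{thm:gap} and Lemma~\ref{lem:deep} to each of the
$2^{n-m}$ subcubes, and put $M=8\cdot2^ne^{-\tau}$. We find that $H_S$ agrees with $S$, and that
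it computes the same function as $H_{S'}$ for some $S'\subseteq S$ with $|S'|\le M$. We also find
that predicting with $H_S$, where $S$ is the set of past mistakes, leads to at most
$M\le2^{n-\sigma}$ mistakes. By Claim~\ref{clm:occam}, the PAC learner needs only
$N=O(nM\log(2/\delta)/\epsilon)$ examples.

\medskip
\noindent\textbf{Running time.}
The online learner does not build circuits. It keeps its mistakes in a trie. On input $(u,z)$ it
retrieves $S_u$ and computes $h_{S_u}(z)$, in time $\poly(n)\,2^{cm}\le2^{\beta n}$.

The PAC learner removes repeated examples with a trie and then runs \subcube{}. In line~1, the
table entry for $(z,b)$ is the OR of the tests $[u=u']$ over all examples $((u',z),b)\in S$. Each
example occurs in exactly one such OR, so this circuit has size $O(n|S|+2^m)$. Line~2 takes time
$2^{cm}\le2^{n/4}$. The total time is
\[
\poly(n)\cdot\big(N+2^{n/4}\big)\le2^{n-\tau/2}\cdot\log(2/\delta)/\epsilon,
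\]
by the two bounds on $\tau$ above.
\end{proof}

\begin{remark}\label{rem:cost}
The output of \subcube{} has size at most $2^{n-\sigma}\log(2/\delta)/\epsilon$. With random
access to the stored examples, it can be evaluated at any point in time $2^{\beta n}$. We do not
know how to evaluate it on the whole sample in time below $2^n$. Similarly, in the online model
the mistake bound and the time per example are each below $2^n$, but their product is not.
Theorem~\ref{thm:two} has neither limitation.
\end{remark}

\section{Limits of the Lifting}

Two standard examples show that the degrees used above cannot be lowered by much. They limit our
method, and they are not lower bounds for learning. In both we use that
$r_\ell(B)=\binom{n}{\le\ell}$ exactly when no nonzero multilinear polynomial of degree at most
$\ell$ vanishes on $B$. If this holds for both label classes, then $f$ has no gap at degree
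$\ell$, as $X=\bits^n$ shows.

\begin{proposition}
Let $n=t^2$ and $f=\bigvee_{i\le t}\bigwedge_{i'\le t}x_{ii'}$. Then $f$ has no
$(\ell,\gamma)$-gap with $\ell<\sqrt n$ and $\gamma>0$.
\end{proposition}

\begin{proof}
Let $q\ne0$ have degree less than $t$, and let $x_A$ be a monomial of $q$ of largest degree.
Fixing variables outside $A$ does not change the coefficient of $x_A$, so $q$ does not vanish on
the resulting subcube. The set $A$ misses some term of $f$ entirely, and fixing that term's
variables to $1$ forces $f=1$. The set $A$ also misses a variable of every term, and fixing these
variables to $0$ forces $f=0$. So $q$ vanishes on neither label class.
\end{proof}

\begin{proposition}\label{prop:balls}
Suppose that $f$ is $0$ on all inputs of weight at most $\ell$, and $1$ on all inputs of weight
at least $n-\ell$. Then $f$ has no $(\ell,\gamma)$-gap with $\gamma>0$.
\end{proposition}

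\begin{proof}
Let $q\ne0$ have degree at most $\ell$, and let $x_A$ be a monomial of $q$ of smallest degree.
Then $q$ is nonzero at the indicator vector of $A$, which lies in $f^{-1}(0)$. The same argument
for $q(1-x_1,\dots,1-x_n)$ gives a point of $f^{-1}(1)$ at which $q$ is nonzero.
\end{proof}

Ajtai~\cite{Ajt83} showed that polynomial-size circuits of depth three can reject all inputs of
weight at most $n/3$ and accept all inputs of weight at least $2n/3$. By
Proposition~\ref{prop:balls}, a gap for depth three therefore needs linear degree, and the lifted
space has dimension $2^{\Omega(n)}$. Whether $\AC[p]$ can be learned from examples in time
$2^{o(n)}$ remains open.

\begin{thebibliography}{99}\small

\bibitem{Ajt83} M.~Ajtai. $\Sigma^1_1$-formulae on finite structures.
\emph{Annals of Pure and Applied Logic} 24, 1983.

\bibitem{BEHW87} A.~Blumer, A.~Ehrenfeucht, D.~Haussler and M.~Warmuth. Occam's razor.
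\emph{Information Processing Letters} 24, 1987.

\bibitem{BCG21} E.~Boyle, G.~Couteau, N.~Gilboa, Y.~Ishai, L.~Kohl and P.~Scholl.
Low-complexity weak pseudorandom functions in AC0[MOD2]. \emph{CRYPTO}, 2021.

\bibitem{Bra26} K.~Braun. An exponential lower bound for the bit pigeonhole principle in
resolution over parities. arXiv:2609.23015, 2026.

\bibitem{Bsh96} N.~Bshouty. A subexponential exact learning algorithm for DNF using equivalence
queries. \emph{Information Processing Letters} 59, 1996.

\bibitem{CIKK16} M.~Carmosino, R.~Impagliazzo, V.~Kabanets and A.~Kolokolova.
Learning algorithms from natural proofs. \emph{CCC}, 2016.

\bibitem{CDV21} A.~Chen, A.~De and A.~Vijayaraghavan. Learning a mixture of two subspaces over
finite fields. \emph{ALT}, 2021.

\bibitem{CS16} G.~Cohen and I.~Shinkar. The complexity of DNF of parities. \emph{ITCS}, 2016.

\bibitem{GJK24} T.~Gur, M.~M.~Jahanara, M.~M.~Khodabandeh, N.~Rajgopal, B.~Salamatian and
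I.~Shinkar. On the power of interactive proofs for learning. \emph{STOC}, 2024.

\bibitem{HSW90} D.~Helmbold, R.~Sloan and M.~Warmuth. Learning nested differences of
intersection-closed concept classes. \emph{Machine Learning} 5, 1990.

\bibitem{KKL20} V.~Kabanets, S.~Koroth, Z.~Lu, D.~Myrisiotis and I.~C.~Oliveira. Algorithms and
lower bounds for de Morgan formulas of low-communication leaf gates. \emph{CCC}, 2020.

\bibitem{KMV08} A.~Kalai, Y.~Mansour and E.~Verbin. On agnostic boosting and parity learning.
\emph{STOC}, 2008.

\bibitem{KeS05} P.~Keevash and B.~Sudakov. Set systems with restricted cross-intersections and
the minimum rank of inclusion matrices. \emph{SIAM Journal on Discrete Mathematics} 18, 2005.

\bibitem{KS04} A.~Klivans and R.~Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$.
\emph{Journal of Computer and System Sciences} 68, 2004.

\bibitem{KoS18} S.~Kopparty and S.~Srinivasan. Certifying polynomials for $\AC[\oplus]$ circuits,
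with applications to lower bounds and circuit compression. \emph{Theory of Computing} 14, 2018.

\bibitem{LMN93} N.~Linial, Y.~Mansour and N.~Nisan. Constant depth circuits, Fourier transform,
and learnability. \emph{Journal of the ACM} 40, 1993.

\bibitem{NW15} Z.~Nie and A.~Y.~Wang. Hilbert functions and the finite degree Zariski closure in
finite field combinatorial geometry. \emph{Journal of Combinatorial Theory, Series A} 134, 2015.

\bibitem{OS17} I.~C.~Oliveira and R.~Santhanam. Conspiracies between learning algorithms, circuit
lower bounds, and pseudorandomness. \emph{CCC}, 2017.

\bibitem{OSS19} I.~C.~Oliveira, R.~Santhanam and S.~Srinivasan. Parity helps to compute majority.
\emph{CCC}, 2019.

\bibitem{Pan26} S.~Pang. A degree--size relation for resolution over polynomials.
arXiv:2610.00837, 2026.

\bibitem{Raz87} A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete
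basis with logical addition. \emph{Mathematical Notes} 41, 1987.

\bibitem{ST17} R.~Servedio and L.-Y.~Tan. What circuit classes can be learned with non-trivial
savings? \emph{ITCS}, 2017.

\bibitem{Smo87} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit
complexity. \emph{STOC}, 1987.

\bibitem{Val84} L.~Valiant. A theory of the learnable. \emph{Communications of the ACM} 27, 1984.

\end{thebibliography}
\end{document}
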